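\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Nm{Nm}
\def\bQ{{\mathbf{Q}}} \def\bZ{{\mathbf{Z}}} \def\bF{{\mathbf{F}}}
\def\bR{{\mathbf{R}}} \def\bC{{\mathbf{C}}} \def\bA{{\mathbf{A}}}
\def\cO{{\mathcal{O}}} \def\cB{{\mathcal{B}}} \def\cE{{\mathcal{E}}}
\def\rH{{\rm H}} \def\fX{{\mathfrak{X}}} \def\fd{{\mathfrak{d}}}
\def\alg{{\rm alg}} \def\trc{{\rm trc}} \def\fl{{\rm fl}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[K3 surfaces with given zeta function]{K3 surfaces over finite fields \\ with given zeta function}
\author{Claude}
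\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which zeta functions occur for K3 surfaces of finite height over a finite field $\bF_q$ of odd characteristic. Both the algebraic and the transcendental part are prescribed, the field is not extended, and semi-stable reduction is not assumed. The answer consists of local conditions on the N\'eron--Severi lattice and a finite list of excluded lattices that does not depend on $q$. For a typical Weil polynomial with given algebraic part, it reduces to the square condition of Elsenhans and Jahnel. As an application we find, for large $q$, all possible numbers of points of a K3 surface over $\bF_q$, away from the two ends of their range.
\end{abstract}

\maketitle

\section*{Introduction}

Let $q=p^a$ be a prime power. Knowing the zeta function of a K3 surface $X$ over $\bF_q$ amounts to knowing its \emph{$L$-function}
\[
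	L(X,T)=\det\big(1-T\Frob,\ \rH^2(X_{\bar\bF_q},\bQ_\ell(1))\big),
\]
a polynomial of degree $22$. We write $L=L_\alg L_\trc$, where $L_\alg$ collects the roots that are roots of unity. If $X$ has finite height $h$, then by \cite[Thm.~1]{Taelman16} the factor $L_\trc$ is admissible in the following sense.

\begin{definition}
A polynomial $L_\trc\in 1+T\bZ[1/p][T]$ of degree $2d$ is \emph{admissible} if
\begin{enumerate}
\item its complex roots have absolute value $1$, and none is a root of unity;
\item its $p$-adic Newton polygon has vertices $(0,0)$, $(h,-a)$, $(2d-h,-a)$, $(2d,0)$, where $1\le h\le d\le 10$;
\item it is a power $Q^e$ of an irreducible $Q\in\bQ[T]$, and exactly one irreducible factor of $Q$ over $\bQ_p$ has negative slope.
\end{enumerate}
\end{definition}

Taelman \cite[Thm.~2]{Taelman16} proved that every admissible polynomial comes from a K3 surface after an unspecified extension of $\bF_q$, assuming a strong form $(\star)$ of potential semi-stable reduction. Ito \cite{Ito} removed the assumption for $p\geq 7$. Extending the field erases $L_\alg$, so these theorems leave open which polynomials $L$ occur over $\bF_q$ \cite[Problem~3.1]{AP}. One must have $L(1)=0$, and $qL(-1)$ must be a square, possibly zero \cite{EJ,KS}. Auel and Shaikh \cite{AS} recently derived further restrictions from sphere packing bounds. These exclude more than half of the candidates over $\bF_2$ listed in \cite{KS}.

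Our main result is a necessary and sufficient condition. Let $U$ be the hyperbolic plane, and call a vector of square $-2$ a \emph{root}. For a prime $\ell$, let $L_\ell\in 1+T\bZ_\ell[T]$ be the factor of $L_\trc$ whose roots are the $\ell$-adic units. Thus $L_\ell=L_\trc$ if $\ell\neq p$. Put $r_\ell=11$ for $\ell\ne p$ and $r_p=11-h$.

\begin{theorem}\label{thm:main}
Let $q$ be odd and let $L_\trc$ be admissible of degree $2d$. Let $N$ be an even lattice of signature $(1,21-2d)$ with an isometry $\varphi$ of finite order. There is a K3 surface $X$ over $\bF_q$ with
\[
	L_\trc(X,T)=L_\trc\quad\text{and}\quad \big(\NS(X_{\bar\bF_q}),\Frob\big)\cong(N,\varphi)
\]
if and only if the following hold.
\begin{enumerate}
\item[(a)] The fixed lattice $N^\varphi$ contains a vector of positive square, and $(N^\varphi)^\perp$ contains no root.
\item[(b)] For every prime $\ell$ there are a primitive embedding of $N\otimes\bZ_\ell$ in $M_\ell=U^{r_\ell}\otimes\bZ_\ell$ and a semi-simple isometry $\gamma_\ell$ of $M_\ell$ extending $\varphi$, such that $\det(1-T\gamma_\ell,\,N^\perp)=L_\ell$.
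\end{enumerate}
\end{theorem}

Such a surface has $L_\alg=\det(1-T\varphi)$, so the theorem describes all zeta functions of K3 surfaces of finite height over $\bF_q$. For a given $L$ only finitely many pairs $(N,\varphi)$ have to be considered (Remark \ref{rem:finite}). Moreover, (a) can be traded for a local condition, namely that certain sublattices of $N$ avoid a fixed finite list of genera (Proposition \ref{prop:list}).

For most polynomials the lattice can be eliminated from the statement.

\begin{theorem}\label{thm:explicit}
There is an absolute constant $B$ with the following property. Let $q$ be odd, and let $L=L_\alg L_\trc\in 1+T\bQ[T]$ have degree $22$, with $L_\alg$ a product of cyclotomic polynomials up to sign, and $L_\trc$ admissible and irreducible. Assume:
\begin{enumerate}
\item[$(\dagger)$] for every root $\zeta$ of $L_\alg$, say of order $n$, there are two primes $\ell>B$ with $\ell\neq p$ and $\ell\equiv-1 \bmod n$ such that $L_\trc(\zeta)$ has odd valuation at some place of $\bQ(\zeta)$ above $\ell$.
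\end{enumerate}
Then $L$ is the $L$-function of a K3 surface over $\bF_q$ if and only if $L(1)=0$ and $qL(-1)$ is a square.
\end{theorem}

Some hypothesis like $(\dagger)$ is needed, by \cite{AS}. But it is almost always satisfied.

\begin{theorem}\label{thm:density}
Fix a product $C$ of cyclotomic polynomials of degree $22-2d$, with $1\le d\le10$, normalized by $C(0)=1$ and satisfying $C(1)=0$. If $d=1$, assume that $C(-1)=0$. Consider the polynomials $L=C\cdot L_\trc$ of degree $22$ with $L_\trc$ admissible and $qL(-1)$ a square. The proportion of them that are $L$-functions of K3 surfaces over $\bF_q$ tends to $1$ as $q\to\infty$ through odd prime powers.
\end{theorem}

A K3 surface over $\bF_q$ has $1+t+q^2$ points with $-20q\le t\le 22q$. We obtain an analogue of the theorem of Deuring and Waterhouse on elliptic curves.

\begin{theorem}\label{thm:points}
Let $\epsilon>0$, and let $q=p^a$ be odd and sufficiently large in terms of $\epsilon$. Let $t$ be an integer with $-(20-\epsilon)q\le t\le(22-\epsilon)q$. There is a K3 surface over $\bF_q$ with exactly $1+t+q^2$ points if and only if $p\nmid t$ or $q\mid t^2$.
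\end{theorem}

As in \cite{Taelman16}, the surface in Theorem \ref{thm:main} is the reduction of a complex K3 surface with complex multiplication. We choose its integral cohomology so that good reduction can be proved and the N\'eron--Severi lattice does not change (\S\ref{sec:reduction}). The main theorem of CM and the Torelli theorem then give a descent datum to $\bF_q$ (\S\ref{sec:existence}). Theorem \ref{thm:explicit} requires the construction of a suitable lattice $N$, and above all the removal of its roots (\S\ref{sec:lattices}). Theorems \ref{thm:density} and \ref{thm:points} follow by counting (\S\ref{sec:counting}).

\begin{remark}
For ordinary surfaces, and assuming $(\star)$, Theorem \ref{thm:main} is close to Taelman's classification by lattices with Frobenius \cite{Taelman20}, which Brandhorst and Takada \cite{BrT} turned into an algorithm. The idea of proving good reduction by combining twisted sheaves with Hecke orbits is due to Bragg and Yang \cite{BY}. Their criterion assumes the Hecke orbit conjecture, for which see \cite{DvH}, and a line bundle of degree prime to $p$. Our surfaces need not have such a line bundle, so we argue directly. In \S\ref{sec:lattices} we correct local invariants at primes where two factors of $L$ meet. This idea comes from the work of Gross and McMullen \cite{GM} and Bayer-Fluckiger \cite{Bayer} on isometries of unimodular lattices.
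\end{remark}

\begin{remark}
Several things are not done here. We do not treat supersingular surfaces, for which the relevant tool is Ogus's Torelli theorem \cite{Ogus83}. We do not compute the finite list. The constant $B$ is ineffective, because Siegel's theorem is used when $-1$ is a double root of $L$. Finally, for $p=2$ we obtain the existence statements in Theorems \ref{thm:main} and \ref{thm:explicit} only under $(\star)$. Their proofs use that $p$ is odd only in Proposition \ref{prop:good}, which under $(\star)$ follows from \cite{LM}.
\end{remark}

\section{Local properties of the N\'eron--Severi lattice}\label{sec:necessary}

\subsection{Recap on lattices}
An even unimodular $\bZ_\ell$-lattice is determined by its rank and its determinant modulo squares. In particular the K3 lattice $\Lambda_{K3}$ becomes $U^{11}$ over $\bZ_\ell$. If $\gamma$ is an isometry of a quadratic space $W$, and $f=\det(1-T\gamma)$ does not vanish at $\pm1$, then modulo squares
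\begin{equation}\label{eq:det}
	\det W=f(1)f(-1).
\end{equation}

Let $M$ be an even unimodular lattice over $\bZ$ or $\bZ_\ell$, and let $b\in M\smallsetminus \ell M$ satisfy $\ell^2\mid b^2/2$. The \emph{$\ell$-neighbour} $M_b$ is generated by $b/\ell$ and the $x\in M$ with $\ell\mid x\cdot b$. It is even and unimodular, and $b/\ell$ is primitive in it.

\begin{lemma}\label{lem:chain}
Any two even unimodular $\bZ_\ell$-lattices $M$, $M'$ in the same quadratic space are joined by a chain of neighbours.
\end{lemma}

\begin{proof}
If $M\ne M'$, choose $x\in M'\smallsetminus M$ with $b=\ell x\in M$. Then $M_b$ contains $x$ and $M\cap M'$. Use induction on $[M':M\cap M']$.
\end{proof}

\subsection{Necessity in Theorem \ref{thm:main}}
Let $X$ be a K3 surface of finite height $h$ over $\bF_q$, with $q$ odd. Put $\bar X=X_{\bar\bF_q}$ and $N=\NS(\bar X)$. An ample class on $X$ is fixed by $\varphi$ and is orthogonal to no root. This gives (a).

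By \cite{MP15}, the Tate conjecture holds for $X$, and the Kuga--Satake construction shows that Frobenius is semi-simple on $\ell$-adic and crystalline cohomology. For $\ell\neq p$ we take $M_\ell=\rH^2(\bar X,\bZ_\ell(1))$, which is isomorphic to $\Lambda_{K3}\otimes\bZ_\ell$ because $\bar X$ lifts to characteristic zero.

For $\ell=p$ we take $M_p=\rH^2_\fl(\bar X,\bZ_p(1))$. It contains $N\otimes\bZ_p$ primitively, and it is the lattice of Frobenius invariants in the slope zero part of $\rH^2_{\rm crys}(\bar X)(1)$ \cite[II.5]{Illusie}. That part is an orthogonal direct summand. So $M_p$ is unimodular of rank $22-2h$, and the Galois action on $N^\perp$ has polynomial $L_p$.

It remains to compute $\det M_p$. By \eqref{eq:det}, the rational number
\[
	-\det(N)\,L_\trc(1)\,L_\trc(-1)
\]
is a square in $\bQ_\ell$ for all $\ell\neq p$, hence is a square. Let $\gamma_1,\ldots,\gamma_h$ be the reciprocal roots of $L_\trc$ of negative valuation. The values of $L_\trc/L_p$ at $1$ and $-1$ have product $(-1)^h\prod_i(\gamma_i-\gamma_i^{-1})^2$, which is $(-1)^h$ times a square in $\bQ_p$. Hence $\det M_p=(-1)^{11-h}$, and (b) holds. \qed

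\begin{remark}\label{rem:finite}
Under (b), the discriminant group of $N\otimes\bZ_\ell$ is equivariantly isomorphic to that of $N^\perp$. It is therefore killed by the resultant of $L_\alg$ and $qL_\trc$. So $\det N$ is bounded in terms of $L$, which leaves finitely many pairs $(N,\varphi)$ up to isomorphism.
\end{remark}

\section{Reduction of K3 surfaces with CM}\label{sec:reduction}

\subsection{Recap on CM theory}\label{subsec:CM}
Let $E$ be a CM field of degree $2d\le 20$, with maximal totally real subfield $E_0$. Let $\lambda\in E_0^\times$ be positive at exactly one real place, and let $V_\trc$ be $E$ with the form
\[
	q_\lambda(x,y)=\tr_{E/\bQ}(\lambda x\bar y).
\]
Suppose that $V=V_\alg\oplus V_\trc$ is isometric to $\Lambda_{K3}\otimes\bQ$. Choose $\iota\colon E\to\bC$ with $\iota(\lambda)>0$, and give $V$ the Hodge structure of K3 type whose $(1,-1)$-part is the $\iota$-eigenline.

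As in \cite[\S3]{Taelman16}, every even unimodular lattice $\Lambda\subset V$ is isomorphic to $\rH^2(X_\Lambda,\bZ(1))$ for a projective K3 surface $X_\Lambda$ with CM by $E$. This surface is defined over a number field, and $\NS(X_\Lambda)=\Lambda\cap V_\alg$. Using $-1$ and reflections in roots, we can arrange for any given class of positive square in $\NS(X_\Lambda)$ to be nef.

We normalize Artin maps to send uniformizers to geometric Frobenius elements. The main theorem of CM (\cite{Rizov}, see also \cite[\S3]{Valloni}) says the following about $X=X_\Lambda$. Let $\sigma$ be an automorphism of $\bC$ over $\iota(E)$, and let $s\in\bA_{E,f}^\times$ have Artin symbol $\sigma|_{E^{\rm ab}}$. Then there is a Hodge isometry $\eta$ from $V_\trc$ to the rational transcendental part of $\rH^2(X^\sigma)$ such that the canonical map on \'etale cohomology satisfies
\begin{equation}\label{eq:CM}
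	\sigma_*=\eta\circ(s/\bar s)^\kappa\quad\text{on }V_\trc\otimes\bA_f .
\end{equation}
Here $\kappa=\pm1$ is a universal sign whose value will not matter.

Let $v$ be a place of $E$ above $p$ with $v\neq\bar v$, and put $h=[E_v:\bQ_p]$. Fix an isomorphism $\bC\cong\bar\bQ_p$ under which $\iota$ induces $v$. We have
\[
	V\otimes\bQ_p=V^0\oplus E_v\oplus E_{\bar v},
\]
where $E_v$ and $E_{\bar v}$ are isotropic and dual to each other, and $V^0$ is orthogonal to both.

\begin{definition}
An even unimodular lattice $\Lambda\subset V$ is \emph{adapted} if $\Lambda\otimes\bZ_p=\Lambda^0\oplus\cO_{E_v}\oplus\cO_{E_v}^\vee$ for a lattice $\Lambda^0\subset V^0$.
\end{definition}

We say that $X_\Lambda$ has \emph{good reduction} if, over the ring of integers of some finite extension of $E_v$, it is the generic fiber of a smooth proper algebraic space.

\subsection{The special fiber}

\begin{proposition}\label{prop:fiber}
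Let $\Lambda$ be adapted, and let $\fX$ be a smooth proper model of $X=X_\Lambda$, with geometric special fiber $X_0$.
\begin{enumerate}
\item The model $\fX$ is projective, and $X_0$ has height $h$.
\item After an extension of the base, every class in $\Lambda^0/p\subset\rH^2(X,\mu_p)$ extends to $\rH^2_\fl(\fX,\mu_p)$. The resulting map $\Lambda^0/p\to\rH^2_\fl(X_0,\mu_p)$ is injective.
\item Specialization $\NS(X)\to\NS(X_0)$ is an isomorphism and identifies the ample cones.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K$ be a finite extension of $E_v$ over which $\fX$ and $\NS(X)$ are defined. Let $\sigma$ lie in the Weil group of $K$, with Artin symbol $s\in E_v^\times$. By \eqref{eq:CM}, it acts on $V_\trc\otimes\bA_f$ as $\beta(s/\bar s)^\kappa$, with $\beta\in E^\times$ and $\beta\bar\beta=1$. As $\sigma$ preserves a lattice, $\beta$ is a unit outside $v$ and $\bar v$, and $v(\beta)=-\kappa v(s)$.

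If $\sigma$ is a Frobenius element, its eigenvalues on $V_\trc\otimes\bQ_\ell$ are the conjugates of $\beta$. None is a root of unity, and exactly $h$ have negative valuation. So $X_0$ has height $h$ and the same Picard number as $X$. A multiple of an ample class on $X_0$ then lifts, which proves (1).

If $\sigma$ lies in inertia, it acts trivially on $\ell$-adic cohomology, so $\beta=1$. Thus inertia acts semi-simply on $V\otimes\bQ_p$. It acts trivially on $V^0$ and has no invariants in $E_v\oplus E_{\bar v}$.

Replace $K$ by the completion of its maximal unramified extension. Let $A$ be the direct limit of $\rH^2_\fl(\fX_{\cO},\mu_{p^\infty})$ over the rings of integers $\cO$ of its finite extensions. The regular scheme $\fX_\cO$ has the same Picard group as its generic fiber, and its Brauer group injects into that of the generic fiber. By the Kummer sequence, $A$ is a subgroup of $\Lambda\otimes\bQ_p/\bZ_p$.

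By Artin and Mazur \cite[IV.1--2]{AM}, $A$ is the group of torsion points of the enlarged formal Brauer group of $\fX$. (For the passage from formal to algebraic classes see also \cite{BO}.) Explicitly, there is an exact sequence
\[
	0\to \Psi[p^\infty]\to A\to\rH^2_\fl(X_0,\mu_{p^\infty})\to0,
\]
where $\Psi$ is the formal Brauer group of $\fX$, of height $h$, and the last term is isomorphic to $(\bQ_p/\bZ_p)^{22-2h}$.

So the Tate module $T_pA$ is a saturated submodule of $\Lambda\otimes\bZ_p$. It is an extension of a trivial Galois module of rank $22-2h$ by $T_p\Psi$. The module $T_p\Psi$ has no invariants, since $\Psi(\cO)$ has finite torsion. By semi-simplicity, $T_p\Psi$ lies in $E_v\oplus E_{\bar v}$, and $T_pA=\Lambda^0\oplus T_p\Psi$. This proves (2).

For every prime $\ell$, the map $\NS(X)/\ell\to\rH^2_\fl(X_0,\mu_\ell)$ is injective. For $\ell=p$ this follows from (2), and otherwise from smooth proper base change. The map factors through $\NS(X_0)/\ell$. Since the ranks agree, $\NS(X)=\NS(X_0)$. The two ample cones are chambers for the same roots and one contains the other, so they are equal.
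\end{proof}

\subsection{Changing the lattice}

\begin{proposition}\label{prop:isogeny}
If $X_\Lambda$ has good reduction for one adapted $\Lambda$, then it has good reduction for all adapted $\Lambda$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:chain} to $\Lambda\otimes\bZ_\ell$ for $\ell\neq p$, and to $\Lambda^0$. It shows that it suffices to pass from $\Lambda$ to an $\ell$-neighbour $\Lambda_b$, where $b\bmod p$ lies in $\Lambda^0/p$ if $\ell=p$.

Put $X=X_\Lambda$ and $N=\NS(X)$. Let $\alpha\in\Br(X)$ be the class with $B$-field $b/\ell$, and consider the primitive isotropic Mukai vector
\[
	\mathbf v=\ell\exp(b/\ell)=(\ell,\ b,\ b^2/2\ell).
\]
The map $(r,x,s)\mapsto x-rb/\ell$ is a Hodge isometry from $\mathbf v^\perp/\bZ\mathbf v$ onto $\Lambda_b$. By Yoshioka's theorem \cite[\S3]{Yoshioka} and the Torelli theorem, $X_{\Lambda_b}$ is therefore the moduli space of stable $\alpha$-twisted sheaves on $X$ with Mukai vector $\mathbf v$, for a generic polarization.

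After extending the base, $\alpha$ extends to the model $\fX$. For $\ell=p$ this is Proposition \ref{prop:fiber}(2). We claim that, for a suitable polarization, semi-stable twisted sheaves on $X_0$ with these invariants are stable.

If $b\notin N+\ell\Lambda$, then by Proposition \ref{prop:fiber} the class $\alpha$ has order $\ell$ on $X_0$. Every twisted sheaf on $X_0$ then has rank divisible by $\ell$, so torsion-free ones of rank $\ell$ are stable. If $b\equiv y\bmod \ell\Lambda$ with $y\in N$, we are dealing with untwisted sheaves with Mukai vector $(\ell,y,y^2/2\ell)$. This vector is primitive on $X_0$ because $\NS(X_0)=N$. A polarization in $N$ outside the walls of $X$ and $X_0$ then has the required property \cite[Ch.~10]{Huybrechts}.

The relative moduli space of semi-stable twisted sheaves on $\fX$ is projective over the base: apply \cite[Thm.~1.1]{Langer} to modules over an Azumaya algebra representing $\alpha$. Let $Y$ be the closure of $X_{\Lambda_b}$ in it. It is flat of relative dimension $2$. A geometric point of its special fiber corresponds to a stable sheaf $\cE$ with $\chi(\cE,\cE)=-\mathbf v^2=0$. By Serre duality, $\Ext^1(\cE,\cE)$ has dimension $2$. So the special fiber of $Y$ has tangent spaces of dimension at most $2$, and $Y$ is smooth.
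\end{proof}

\subsection{Hecke orbits}

\begin{proposition}\label{prop:good}
If $p$ is odd and $\Lambda$ is adapted, then $X_\Lambda$ has good reduction.
\end{proposition}

Choose a primitive $\xi\in\Lambda\cap V_\alg$ with $\xi^2=2m>0$. If $p^2\mid m$, replace $(\Lambda,\xi)$ by $(\Lambda_\xi,\xi/p)$, using the $p$-neighbour. By Proposition \ref{prop:isogeny} we may thus assume that $p^2\nmid m$. Then the lattice $\xi^\perp\subset\Lambda$ is maximal at $p$.

Let $G={\rm GSpin}(\xi^\perp\otimes\bQ)$. Fix a prime $\ell\nmid 2pm$, so that $G$ is split over $\bQ_\ell$. Let $\mathcal S$ be the integral model over $\bZ_{(p)}$ of the Shimura variety of $G$, with level at $p$ given by $\xi^\perp$ and small level $K_\ell K^{\ell}$ away from $p$. Let $S$ be its special fiber. We use the following known facts.

\begin{enumerate}
\item[(S1)] (\cite{MP16}, \cite[\S5.2]{MP19}.) The scheme $S$ is normal of dimension $19$. The Kuga--Satake abelian scheme $\mathcal A$ defines a finite map from $\mathcal S$ to a Siegel moduli scheme. The group $G(\bQ_\ell)$ acts on the tower obtained by shrinking $K_\ell$. This action extends to the minimal compactifications $S^*$, on which the Hodge bundle $\omega$ is ample. The boundary strata of $S^*$ are points and affine curves.
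\item[(S2)] (\cite[\S5]{MP15}.) The scheme $\mathcal S$ is finite \'etale over the integral model $\mathcal S_m$ of the orthogonal Shimura stack of $\xi^\perp$, whose special fiber is geometrically irreducible. The period map extends to an \'etale map to $\mathcal S_m$ from the stack of oriented quasi-polarized K3 surfaces of degree $2m$.
\item[(S3)] (\cite{Ogus01}, applied to the K3 crystal on $S$.) The height defines Hecke-stable closed subschemes $S=S_1\supset S_2\supset\cdots\supset S_{11}$. Each $S_{i+1}$ is the zero locus in $S_i$ of a section of a positive power of $\omega$, and $S_{11}$ is the supersingular locus.
\end{enumerate}

Call a point of $S$ \emph{good} if its image in $\mathcal S_m$ lies in the image of the period map. This is an open condition. By \'etaleness and the Torelli theorem, a K3 surface over $\bar\bQ_p$ whose period point reduces to a good point has good reduction.

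\begin{lemma}\label{lem:ss}
Every point of $S_{11}$ is good.
\end{lemma}

\begin{proof}
A supersingular K3 surface over $k((t))$, with $k$ algebraically closed of odd characteristic, has potentially good reduction (\cite{RZS} for $p\ge5$, \cite[\S5.2]{BL} for $p=3$). After finitely many flops, a quasi-polarization of degree $2m$ is nef on the special fiber (\cite{Ogus83}, \cite[\S4]{LM}). It stays primitive because $p^2\nmid m$. So the good part of $S_{11}$ is closed as well as open.

Let $C$ be a connected component of $S_{\bar\bF_p}$. It is irreducible, and it surjects onto the geometric special fiber of $\mathcal S_m$. The K3 surface of Artin invariant $1$ has $U$ in its N\'eron--Severi lattice, so it has a quasi-polarization of degree $2m$. Hence $C\cap S_{11}$ contains a good point, and it suffices to show that $C\cap S_{11}$ is connected.

Cut the closure of $C$ in $S^*$ with two general hyperplanes. The result $C'$ misses the boundary, and is irreducible and projective of dimension $17$. The set $C'\cap S_{11}$ is obtained from $C'$ by taking ten successive zero loci of sections of ample line bundles. It is connected by Grothendieck's connectedness theorem \cite[XIII]{SGA2}. Every irreducible component of $C\cap S_{11}$ has dimension at least $9$, and so meets $C'$.
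\end{proof}

The next argument extends Chai's proof \cite{Chai} that points with finite Hecke orbit are supersingular.

\begin{lemma}\label{lem:hecke}
Every non-empty closed subset of $S$ that is stable under the $\ell$-adic Hecke correspondences meets $S_{11}$.
\end{lemma}

\begin{proof}
Suppose not, and let $Z$ be a minimal counterexample, of dimension $\delta$. By minimality $Z\subset S_i\smallsetminus S_{i+1}$ for some $i\le10$. A power of $\omega$ is trivial on $Z$, so $Z$ contains no complete curve. Cutting the closure of $Z$ in $S^*$ with $\delta-1$ general hyperplanes shows that $\delta\le2$. It also shows that, if $\delta>0$, the closure meets the boundary in dimension $\delta-1$.

We define a finite non-empty set of valuations on the function fields of the $\delta$-dimensional components of $Z$. They have rank $\delta$ and finite residue field.
\begin{itemize}
\item If $\delta=0$, take the trivial valuations.
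\item If $\delta=1$, take the places centered on the boundary.
\item If $\delta=2$, take a divisorial valuation centered on a curve in the boundary, followed by a place of its residue field centered on a zero-dimensional stratum. These exist because the one-dimensional strata are affine.
\end{itemize}
The same definition applies at every level of the tower. So $G(\bQ_\ell)$ acts on the inverse limit of these sets, and $K_\ell$ has finitely many orbits on it.

Let $y$ be an element of the limit. Its stabilizer $D\subset K_\ell$ is a decomposition group. Wild inertia has finite image in $K_\ell$, tame inertia has rank at most $\delta$, and the residue field is finite. So the Lie algebra $\fd$ of $D$ has dimension at most $3$.

The stabilizer of $y$ in $G(\bQ_\ell)$ contains $D$ as an open subgroup, and therefore normalizes $\fd$. It is cocompact, because there are finitely many $K_\ell$-orbits. By \cite[Prop.~9.3]{BT}, the normalizer of $\fd$ contains a Borel subgroup of the split group $G_{\bQ_\ell}$.

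Consider a subspace of $\mathfrak{so}_{21}$ stable under a Borel subgroup and not contained in its nilpotent radical. It contains a non-zero element $\tau$ of the Cartan subalgebra. It then contains the positive root spaces on which $\tau$ acts non-trivially, and there are at least $19$ of these. Hence the image of $\fd$ in $\mathfrak{so}_{21}$ consists of nilpotent elements. So every element of $D$ acts on $\xi^\perp\otimes\bQ_\ell$ with roots of unity as eigenvalues.

If $\delta=0$, apply this to Frobenius. Its eigenvalues on the Tate module of $\mathcal A$ agree up to roots of unity, so $\mathcal A$ is supersingular at $y$. This is a contradiction.

If $\delta>0$, then $\mathcal A$ does not have potentially good reduction at the divisorial valuation underlying $y$, because $\mathcal S$ is finite over the Siegel scheme. The logarithm of its monodromy is a non-zero nilpotent element of $\mathfrak{so}_{21}$. A Frobenius element of $D$ multiplies it by a non-trivial power of $p$. This is again a contradiction.
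\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Lift the period point of $(X_\Lambda,\xi)$ to $\mathcal S(\bar\bQ_p)$. The Kuga--Satake variety has CM, so this point has a reduction $x\in S$. By Lemmas \ref{lem:ss} and \ref{lem:hecke}, the closure of the $\ell$-adic Hecke orbit of $x$ contains a good point. As goodness is open, the orbit itself contains one. That point is the reduction of the period point of $X_{\Lambda'}$, for a lattice $\Lambda'$ that differs from $\Lambda$ only at $\ell$. So $X_{\Lambda'}$ has good reduction, and Proposition \ref{prop:isogeny} applies.
\end{proof}

\section{Existence of a K3 surface with given $N$ and $L_\trc$}\label{sec:existence}

We now prove the sufficiency of (a) and (b) in Theorem \ref{thm:main}. Let $\gamma$ be a reciprocal root of $L_\trc=Q^e$, and put $F=\bQ(\gamma)$. This is a CM field with $\bar\gamma=\gamma^{-1}$. Let $F_0$ be its maximal totally real subfield. There is a unique place $w$ of $F$ with $w(\gamma)<0$. It differs from $\bar w$, and $[F_w:\bQ_p]=h/e$.

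\subsection{The transcendental space}
Let $W_\ell$ be the orthogonal complement of $N$ in $M_\ell\otimes\bQ_\ell$. For $\ell=p$, add to it the hyperbolic space $F_w^e\oplus F_{\bar w}^e$. Then for all $\ell$ we have
\begin{equation}\label{eq:complement}
	(N\otimes\bQ_\ell)\oplus W_\ell\cong\Lambda_{K3}\otimes\bQ_\ell .
\end{equation}
Letting $\gamma$ act through $\gamma_\ell$ makes $W_\ell$ a free $F\otimes\bQ_\ell$-module of rank $e$, whose form is the trace of a hermitian form. We obtain a hermitian space $W_u$ for every finite place $u$ of $F_0$. It is classified by its determinant modulo norms \cite[Ch.~10]{Scharlau}.

\begin{lemma}\label{lem:global}
There are a CM extension $E/F$ of degree $e$ in which $w$ has a unique extension, and an element $\lambda\in E_0^\times$ positive at exactly one real place, such that $(E,q_\lambda)\otimes\bQ_\ell$ is $F$-linearly isometric to $W_\ell$ for all $\ell$.
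\end{lemma}

\begin{proof}
There is a finite set $\Sigma$ of places of $F_0$, none split in $F$, such that every other non-split finite place $u$ is unramified in $F$ and $W_u$ contains a unimodular lattice. The place below $w$ splits in $F$, so it is not in $\Sigma$. By weak approximation, choose a totally real extension $E_0/F_0$ of degree $e$ in which the places of $\Sigma$ split completely and the place below $w$ has a unique extension. Put $E=E_0F$.

We claim that every $W_u$ has the form $\tr_{E/F}(\lambda_u x\bar y)$ with $\lambda_u\in(E_0\otimes F_{0,u})^\times$. The determinant of this form is $\Nm(\lambda_u)$ times the discriminant of $E_0/F_0$. This proves the claim for $u\in\Sigma$. For $u$ split in $F$ there is only one isometry class. Let $u\notin\Sigma$ be inert in $F$. If some place of $E_0$ above $u$ has odd residue degree, then both classes of determinants occur. Otherwise all places of $E_0$ above $u$ split in $E$. The form is then hyperbolic, and so is $W_u$. This proves the claim. We may take $\lambda_u=1$ for almost all $u$. Choose $\lambda_\infty\in(E_0\otimes\bR)^\times$ with exactly one positive coordinate.

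Write $E=E_0(\sqrt\vartheta)$. At each place of $\bQ$, the Hasse invariant of the local form just chosen differs from that of $q_1$ by the sum of the invariants of the quaternion algebras $(\lambda_u,\vartheta)$ above that place \cite[Thm.~4.3]{BCM}. By \eqref{eq:complement} and the Hasse--Minkowski theorem, $N\otimes\bQ$ embeds in $\Lambda_{K3}\otimes\bQ$. Our local forms, including the real one, are the localizations of its complement. Hilbert reciprocity for this complement and for $q_1$ shows that the invariants of all the $(\lambda_u,\vartheta)$ sum to zero. By class field theory, some $\lambda\in E_0^\times$ agrees with $\lambda_\infty$ and with every $\lambda_u$ up to local norms from $E$.
\end{proof}

Put $V=(N\otimes\bQ)\oplus(E,q_\lambda)$. There are exactly two places of $E$ at which $\gamma$ is not a unit. They are conjugate and have degree $h$. Let $v$ be the one with $v(\gamma^{-\kappa})>0$, where $\kappa$ is the sign in \eqref{eq:CM}. We are now in the situation of \S\ref{subsec:CM}.

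Define an adapted lattice $\Lambda\subset V$ by its completions. At almost all primes, $N\oplus\cO_E$ is even, unimodular and stable under $\varphi\oplus\gamma$, and there we use it. At the other primes $\ell\neq p$ we use $M_\ell$, and at $p$ we take $\Lambda^0=M_p$. Then $\Lambda\cap(N\otimes\bQ)=N$.

Let $\psi$ be the isometry of $V\otimes\bA_f$ that is the identity on $E_v\oplus E_{\bar v}$ and is $\varphi\oplus\gamma$ on the complement. By construction, $\psi$ preserves $\Lambda\otimes\hat\bZ$.

\subsection{Descent to $\bF_q$}
By (a), there is a class $\xi\in N^\varphi$ of positive square that is orthogonal to no root. We arrange for it to be ample on $X=X_\Lambda$. By Propositions \ref{prop:good} and \ref{prop:fiber}, $X$ has a smooth projective model $\fX$ on which $\xi$ is relatively ample, and $\NS(X_0)=N$.

Choose $\sigma$ in the Weil group of $E_v$ with Artin symbol $s=\gamma^{-\kappa}\in E_v^\times$. The norm of $s$ to $\bQ_p$ has valuation $a$. So $\sigma$ induces the geometric Frobenius of $\bar\bF_q$ over $\bF_q$.

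The id\`ele $(s/\bar s)^\kappa$ equals $\gamma^{-1}$ at $v$ and $\bar v$, and $1$ elsewhere. By \eqref{eq:CM}, the map
\[
	\Theta=\sigma_*\circ\psi^{-1}\colon\ \rH^2(X,\bA_f(1))\to\rH^2(X^\sigma,\bA_f(1))
\]
equals $\eta\circ\gamma^{-1}$ on $V_\trc$, and $\sigma_*\circ\varphi^{-1}$ on $N$. So $\Theta$ comes from a rational Hodge isometry. It is integral, because $\sigma_*$ and $\psi$ are. It maps $\xi$ to the ample class $\xi^\sigma$. By the Torelli theorem, $\Theta=f^*$ for an isomorphism $f\colon X^\sigma\to X$.

Since $f$ respects the polarizations, it extends to an isomorphism $\fX^\sigma\to\fX$ by the theorem of Matsusaka and Mumford \cite{MM}. Its special fiber is an isomorphism between $(X_0,\xi)$ and its Frobenius conjugate. The automorphism group of $(X_0,\xi)$ is finite, so this is a continuous descent datum. It is effective because $\xi$ is ample.

We obtain a K3 surface over $\bF_q$. For $\ell\neq p$, Frobenius acts on its cohomology $\Lambda\otimes\bZ_\ell$ as $\Theta^{-1}\sigma_*=\varphi\oplus\gamma$. It therefore acts on $N$ as $\varphi$, and the transcendental part of the $L$-function is $\det_\bQ(1-\gamma T,\,E)=Q^e$. This proves Theorem \ref{thm:main}. \qed

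\begin{remark}
For odd $p$ this contains \cite[Thm.~2]{Taelman16}, without $(\star)$. Take $E\ni\gamma$ and $V$ as constructed there. By Witt cancellation $V^0\cong U^{11-h}\otimes\bQ_p$, so an adapted lattice $\Lambda$ exists. For suitable $n$, the isometry $1\oplus\gamma^n$ preserves $\Lambda^0$ and all $\Lambda\otimes\bZ_\ell$ with $\ell\ne p$. Then $(\Lambda\cap V_\alg,1)$ satisfies (a) and (b) over $\bF_{q^n}$.
\end{remark}

\section{Existence of a lattice with given $L_\alg$}\label{sec:lattices}

In this section a \emph{pair} $(N,\varphi)$ is an even lattice of rank at most $20$ with an isometry of finite order. Let $\Phi_n$ be the $n$-th cyclotomic polynomial. Let $V_n\subset N\otimes\bQ$ be the kernel of $\Phi_n(\varphi)$, and put $N_n=N\cap V_n$. For a set $I$ of integers $n\geq2$, put $N_I=N\cap\bigoplus_{n\in I}V_n$.

The \emph{genus} of $(N,\varphi)$ consists of the lattices $gN$, where $g$ is an isometry of $N\otimes\bA_f$ commuting with $\varphi$. Such a $g$ can be chosen independently on each $V_n$. Condition (b) depends only on the genus.

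\subsection{Removing roots}

\begin{lemma}\label{lem:minimum}
For every $c$ there is a $B(c)$ with the following property. Let $(K,\varphi)$ be a negative definite pair with $K=K_n$ for some $n\ge2$, and with $|\det K|>B(c)$. Then its genus contains a lattice in which every non-zero vector $y$ has $|y^2|>c$.
\end{lemma}

\begin{proof}
Call $y\neq0$ \emph{short} if $|y^2|\le c$. Rank one is trivial.

Suppose that $n=2$ and that $K$ has rank two. Then $K$ is a multiple of a primitive binary form of discriminant $D$. If the multiple exceeds $c$ there is nothing to prove, so we may assume that $|D|$ is large. By Siegel's class number bound and genus theory, the genus contains $\gg|D|^{1/3}$ classes. The number of reduced forms of discriminant $D$ with first coefficient at most $c$ is bounded in terms of $c$. This settles that case.

In the other cases we use a neighbour. The number of short vectors of $K$ is bounded in terms of $c$, and $n\le66$. So we can choose a prime $r\equiv1\bmod n$ that is large in terms of $c$, does not divide $\det K$, and is $O_c(\log|\det K|)$. If $|\det K|$ is large, then $|\det K|>(cr^2)^{20}$. By Hadamard's inequality, the vectors with $|y^2|\le cr^2$ then lie in a proper primitive $\varphi$-stable sublattice $K'$.

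We claim that there is an isotropic eigenvector $x\in K/rK$ of $\varphi$ such that $x\notin K'/rK'$ and $x\cdot y\neq0$ for all short $y$.

If $n=2$, the rank is at least $3$. The short vectors are non-zero modulo $r$. A smooth quadric of positive dimension over a large field $\bF_r$ has points outside any bounded number of hyperplanes, so $x$ exists.

If $n\ge3$, let $\bar\zeta\in\bF_r$ be the reduction of a primitive $n$-th root of unity $\zeta$. The $\bar\zeta$-eigenspace in $K/rK$ is totally isotropic, and it meets $K'/rK'$ in a proper subspace. For short $y$, the number $\sum_{i=0}^{n-1}\zeta^{-i}(\varphi^iy\cdot y)$ is a non-zero algebraic integer with conjugates bounded by $nc$. It is therefore prime to $r$. So $y$ is not orthogonal to the eigenvector $\sum_i\bar\zeta^{-i}\varphi^iy$. Again we have to avoid only a bounded number of proper subspaces, and the claim follows.

Lift $x$ to an isotropic eigenvector in $K\otimes\bZ_r$. Choose an isotropic eigenvector $x'$ for the inverse eigenvalue, with $x\cdot x'=1$. Let $g$ send $x$ to $x/r$ and $x'$ to $rx'$. Let it be the identity on their orthogonal complement and at all other primes. Then $g$ commutes with $\varphi$.

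Suppose that $y\in gK$ is short. If $y\in K$, then $x\cdot y\equiv0\bmod r$, which was excluded. Otherwise $ry$ lies in $K'$ and is a non-zero multiple of $x$ modulo $rK$, which was also excluded.
\end{proof}

Let $n_0$ be a common multiple of the orders of $\varphi$ for all pairs. Fix $B\geq\max(B(2n_0^2),66)$. Let $\cB$ be the set of isomorphism classes of negative definite pairs $(K,\varphi)$ such that
\begin{itemize}
\item $K_1=0$ and $|\det K_n|\le B$ for all $n$;
\item every lattice in the genus of $(K,\varphi)$ contains a root.
\end{itemize}
This is a finite union of genera, since $\det K$ is bounded.

\begin{proposition}\label{prop:list}
Let $(N,\varphi)$ be a pair of signature $(1,\rho-1)$ that fixes a vector of positive square. Its genus contains a pair satisfying {\rm(a)} if and only if no $N_I$ belongs to $\cB$. This holds in particular if $|\det N_n|>B$ for all $n\ge2$ with $N_n\neq0$.
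\end{proposition}

\begin{proof}
If $N_I\in\cB$, then for every $g$ the lattice $(gN)_I=gN_I$ contains a root, and this root is orthogonal to $V_1$.

Conversely, let $I$ be the set of $n\ge2$ with $|\det N_n|\le B$, and suppose that $N_I\notin\cB$. Choose $g$ on $\bigoplus_{n\in I}V_n$ so that $gN_I$ has no roots. For the other $n\geq2$, use Lemma \ref{lem:minimum} to choose $g$ on $V_n$ so that all non-zero $y\in gN_n$ have $|y^2|>2n_0^2$.

Let $z\in gN$ be a root orthogonal to $V_1$, with components $z_n\in V_n$. Then $n_0z_n\in gN_n$ and $|z_n^2|\le2$. Hence $z_n=0$ for $n\notin I$. So $z\in gN_I$, a contradiction.
\end{proof}

\subsection{Local lattices}
The following form is familiar from the theory of hypergeometric groups, see \cite{IT}. Let $s(x)$ be a separable polynomial of degree $k$ with $s(\pm2)\neq0$. Put
\[
	t(x)=(x^2-4)s(x),\qquad f(T)=(T^2-1)\,T^k s(T+T^{-1}).
\]
For a polynomial $u(x)$ prime to $t$, consider on polynomials modulo $f$ the form
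\begin{equation}\label{eq:form}
	y\cdot z=\sum_{f(\alpha)=0}y(\alpha)\,z(\alpha^{-1})\,u(\alpha+\alpha^{-1})\,\frac{\alpha^k}{f'(\alpha)} .
\end{equation}
The weight $\alpha^k/f'(\alpha)$ equals $1/t'(\alpha+\alpha^{-1})$ for $\alpha\neq\pm1$, and $2/t'(\pm2)$ for $\alpha=\pm1$. So the form is symmetric, and multiplication by $T$ is a semi-simple isometry.

\begin{lemma}\label{lem:euler}
If $s\in\bZ_\ell[x]$ is monic and $u$ is a unit of $\bZ_\ell[x]/(t)$, then \eqref{eq:form} makes $\bZ_\ell[T]/(f)$ an even unimodular lattice, which we denote by $M(s,u)$.
\end{lemma}

\begin{proof}
By Euler's lemma, $y\mapsto\sum y(\alpha)/f'(\alpha)$ generates the dual of $\bZ_\ell[T]/(f)$. This gives unimodularity. Each basis vector $T^i$ has square $2\sum_{t(x)=0}u(x)/t'(x)$, which lies in $2\bZ_\ell$ by Euler's lemma for $t$.
\end{proof}

For $s\in\bQ[x]$, let $A(s)$ be $\bQ[T]/(f)$ with the form \eqref{eq:form} for $u=1$. Its eigenlines for $1$ and $-1$ are $\langle2s(2)\rangle$ and $\langle-2s(-2)\rangle$. By \eqref{eq:det} its determinant is $(-1)^{k+1}$, which is that of a hyperbolic space of the same dimension.

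\subsection{Proof of Theorem \ref{thm:explicit}}
The two conditions are necessary by \cite{EJ}. Assume that they hold. Let $m_n$ be the multiplicity of $\Phi_n$ in $L$. Then $m_1\ge1$ and $m_1\equiv m_2\bmod 2$. Write
\[
	qL_\trc=T^dg(T+T^{-1}),\qquad g\in\bZ[x].
\]

\medskip\noindent\emph{Step 1: a solution with no condition on the signature.}
We construct a rational quadratic space $V'$ of determinant $-1$, with a semi-simple isometry $\gamma$ such that $\det(1-T\gamma)=L$. Write $V'_n$ for the kernel of $\Phi_n(\gamma)$. We require two properties:
\begin{enumerate}
\item[(i)] $\det V'_1$ has sign $(-1)^{m_1-1}$, and $\det V'_2$ has sign $(-1)^{m_2}$;
\item[(ii)] for each $\ell$, the part of $V'\otimes\bQ_\ell$ on which $\gamma$ has unit eigenvalues contains a $\gamma$-stable lattice $M_\ell\cong U^{r_\ell}\otimes\bZ_\ell$.
\end{enumerate}

Let $s$ be the product of $g$ and the minimal polynomials of $2\cos(2\pi/n)$, for those $n\ge3$ with $m_n$ odd. Over $\bZ_\ell$ we can factor $s=s_0s_1$, with $s_0$ monic and $s_1$ congruent to a non-zero constant modulo $\ell$. (If $\ell\neq p$, then $s_1=q$.) The unit part of $A(s)\otimes\bQ_\ell$ is spanned by $M(s_0,s_1^{-1})$. Its complement is zero for $\ell\neq p$, and is hyperbolic of dimension $2h$ for $\ell=p$. So $M(s_0,s_1^{-1})$ has the determinant of a sum of hyperbolic planes, and is therefore such a sum.

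We start from the following space, where a sign indicates a rescaling of the form.
\begin{itemize}
\item If $m_2$ is odd, take $\pm A(s)$.
\item If $m_2>0$ is even, take $\pm A(s)\oplus A(1)$.
\item If $m_2=0$, take $A(s)$, but change the isometry to be $+1$ on its $(-1)$-eigenline.
\end{itemize}
In the last case we have to produce new stable lattices. Since $qL(-1)$ is a square and $m_1$ is even, $|s(-2)|$ is a square. So a primitive vector $b$ of $M(s_0,s_1^{-1})$ on that line has $b^2/2$ of even valuation. As long as $b^2/2$ is not a unit, pass to the neighbour defined by $b$, which is again stable under $T$, and replace $b$ by $b/\ell$. Once $b^2/2$ is a unit, the reflection in $b$ preserves the lattice, and hence so does the new isometry.

In each case, the part of $L$ not yet accounted for is the square of a product of cyclotomic polynomials. Realize it on a hyperbolic lattice $K\oplus K^\vee$, where $K$ is a sum of modules $\bZ[T]/(\Phi_n)$, and add this to the space. We obtain $V'$ satisfying (ii).

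In the first two cases, choose the sign so that $\det V'_2$ has sign $(-1)^{m_2}$. By \eqref{eq:det}, the complement of $V_1'\oplus V_2'$ has positive determinant. Since $\det V'=-1$, property (i) follows in all cases.

\medskip\noindent\emph{Step 2: changing one local invariant.}
Let $\zeta$, $n$ and $\ell$ be as in $(\dagger)$. The place given there defines an element $\theta=\zeta+\zeta^{-1}\in\bZ_\ell$ for which $g(\theta)$ has odd valuation. Decompose $M_\ell$ according to the eigenvalues of $\gamma+\gamma^{-1}$ modulo $\ell$. This decomposition is orthogonal. Let $M^\theta$ be the summand belonging to $\theta$. Since $\ell>66$, it involves no $V'_{n'}$ with $n'\neq n$. We will replace $M^\theta$ by another unimodular lattice with semi-simple isometry, with the same determinant and the same characteristic polynomial. Such a change preserves (ii).

Suppose that $n\ge3$. Then $V'_n$ is a hermitian space over $\bQ(\zeta)$, and our place is inert over $\bQ(\zeta+\zeta^{-1})$. The local invariant is the parity of the valuation of the hermitian determinant. Let $g_\theta$ be the monic factor of $g$ whose roots are congruent to $\theta$. We may replace $M^\theta$ by either of
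\[
	M(g_\theta,1)^\theta\oplus\big(M(x-\theta,1)^\theta\big)^{m_n},\qquad
	M\big((x-\theta)g_\theta,1\big)^\theta\oplus\big(M(x-\theta,1)^\theta\big)^{m_n-1}.
\]
By \eqref{eq:det}, the determinant is unchanged. The first choice has even invariant. The second has odd invariant, since its first summand has weight $1/((\theta^2-4)g_\theta(\theta))$ at $\zeta$. So both invariants are available.

Suppose that $n\le2$. By construction $M^\theta=K'\oplus M'$, where $K'$ is unimodular of rank $m_n-1$ and lies in $V'_n\otimes\bQ_\ell$. The lattice $M'$ has odd rank. It meets $V'_n\otimes\bQ_\ell$ in a line whose determinant has the parity of the valuation of $g(\theta)$. In particular $\det V'_n$ has odd valuation at $\ell$.

If $m_n\ge2$, multiply the form on $M'$, and on one vector of an orthogonal basis of $K'$, by a non-square unit $\nu$. This changes neither $\det M^\theta$ nor $\det V'_n$. It multiplies the Hasse symbol of $V'_n\otimes\bQ_\ell$ by $(\nu,\ell)_\ell=-1$. So both Hasse invariants are available.

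Changes for different $n$ concern different summands, so they can be made independently.

\medskip\noindent\emph{Step 3: the lattice $N$.}
For $n\ge3$ with $m_n>0$, we choose a negative definite hermitian space $V_n$ of rank $m_n$ over $\bQ(\zeta)$. At the first place given by $(\dagger)$ we prescribe the odd invariant. At all other finite places, except the second place given by $(\dagger)$, we prescribe the invariant of $V'_n$. At the second place we take the invariant required by the product formula. Such a space exists by Landherr's theorem \cite[Ch.~10]{Scharlau}.

For $n\le2$, we choose a quadratic space $V_n$ with the determinant of $V'_n$, and with signature $(1,m_1-1)$ or $(0,m_2)$ respectively. By (i), these data are compatible. If $m_n\le1$, take $V_n=V'_n$. Otherwise prescribe the Hasse invariants of $V'_n$ at all primes except one given by $(\dagger)$, where we take the invariant required by the product formula. Such a space exists by \cite[IV, Prop.~7]{Serre}.

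Let $\varphi$ be the resulting isometry of $\bigoplus V_n$. By Step 2, we can choose the $M_\ell$ so that $\bigoplus V_n\otimes\bQ_\ell$ is equivariantly isometric to the kernel of $L_\alg(\gamma)$ in $M_\ell\otimes\bQ_\ell$. Define $N$ by taking $N\otimes\bZ_\ell$ to be the intersection of this kernel with $M_\ell$. For almost all $\ell$ the intersection is a unimodular orthogonal summand of $M_\ell$. There we replace it by the completion of one fixed $\varphi$-stable lattice, so that $N$ is well defined.

The pair $(N,\varphi)$ has signature $(1,21-2d)$, fixes a vector of positive square, and satisfies (b). For each $n\ge2$ with $m_n>0$ there is a prime $\ell>B$ such that $V_n\otimes\bQ_\ell$ contains no unimodular $\varphi$-stable lattice. This prime divides $\det N_n$. By Proposition \ref{prop:list}, some pair in the genus of $(N,\varphi)$ satisfies (a). Theorem \ref{thm:main} now gives the surface. \qed

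\section{Counting polynomials and points}\label{sec:counting}

We keep writing $qL_\trc=T^dg(T+T^{-1})$, with
\[
	g=qx^d+b_1x^{d-1}+\cdots+b_d .
\]
Let $\Omega\subset\bR^d$ be the set of $(b_1/q,\ldots,b_d/q)$ for which $g$ has $d$ distinct roots in $(-2,2)$, none equal to an algebraic number $\zeta+\zeta^{-1}$ of degree at most $10$ with $\zeta$ a root of unity. This is a bounded non-empty open set, independent of $q$. Its boundary lies in a real algebraic hypersurface.

Admissible polynomials correspond to integer points in the closure of $q\Omega$, and those in $q\Omega$ are irreducible. Conversely, consider any integer point of $q\Omega$. By Kronecker's theorem, every irreducible factor of $L_\trc$ has a reciprocal root of negative $p$-adic valuation. If $p\nmid b_1$ there is only one such root, so $L_\trc$ is admissible with $h=1$.

\subsection{Proof of Theorem \ref{thm:density}}
Call an integer point in the closure of $q\Omega$ a \emph{candidate} if $qL(-1)$ is a square. If $C(-1)=0$, this is no condition. Otherwise it says that $g(-2)=(-1)^dcj^2$, where $c$ is the square-free part of $C(-1)$ and $j\geq 0$ is an integer. In that case we use $b_1,\ldots,b_{d-1},j$ as coordinates.

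In both cases the candidates are the integer points of a fixed region, dilated by $q$ in the coordinates $b_i$ and by $\sqrt q$ in the coordinate $j$. As $q\to\infty$, they become equidistributed modulo any fixed integer, and the proportion on the boundary tends to zero. Since $b_1$ is one of the coordinates, a proportion at least $2/3-o(1)$ has $p\nmid b_1$. By Theorem \ref{thm:explicit}, it therefore suffices to show that the proportion of candidates failing $(\dagger)$ tends to zero.

Let $\zeta$ be a root of $C$ of order $n$, and let $\ell>B$ be a prime with $\ell\equiv-1\bmod n$. View $\theta=\zeta+\zeta^{-1}$ in $\bZ_\ell$. If $C(-1)=0$, then $g(\theta)$ is an affine function of $b_d$ with slope $1$. Otherwise it is an affine function of $b_{d-1}$ with slope $\theta+2$, which is a unit because $\zeta\neq-1$. So $g(\theta)$ has valuation exactly $1$ for a proportion $(\ell-1)/\ell^2+o(1)$ of the candidates.

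For any fixed finite set of primes $\ell$, these events are asymptotically independent. By Dirichlet's theorem, the sum of their probabilities over all $\ell$ diverges. So with probability tending to $1$, at least three of them occur. At least two of the corresponding primes differ from $p$. \qed

\subsection{Proof of Theorem \ref{thm:points}}
For a surface of finite height we have $t=q\tr\varphi-b_1$. The Newton polygon shows that $p\nmid b_1$ if $h=1$, and that $v_p(b_1)\ge a/2$ if $h\geq2$. For a supersingular surface, $q\mid t$. So the condition is necessary.

For the converse we may assume $\epsilon<1$, and we take $d=10$. If $t\le0$, put $L_\alg=1-T^2$ and $b_1=-t$. If $t>0$, put $L_\alg=(1-T)^2$ and $b_1=2q-t$. In both cases $|b_1|\le(20-\epsilon)q$. Every slice of $\Omega$ with first coordinate in $(-20,20)$ is non-empty. By compactness there is a $\delta>0$, depending only on $\epsilon$, such that the slice of $q\Omega$ at $b_1$ contains a cube of side $\delta q$. We choose $b_2,\ldots,b_{10}$ near the center of this cube.

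If $p\nmid t$, any choice is admissible. If $q\mid t^2$, choose $b_2$ prime to $p$, so that the Newton polygon has the required shape with $h=2$. If $a$ is odd, the quadratic factor of negative slope is irreducible over $\bQ_p$, because its slope is not an integer. If $a$ is even, we also require $b_1^2/q-4b_2$ to be a non-residue modulo $p$. This is possible because $p\le\sqrt q$, and it again makes that factor irreducible. In all cases $L_\trc$ is then irreducible and admissible, whatever the other coefficients in the cube are.

Among the first five primes greater than $B$, choose four, $\ell_1,\ldots,\ell_4$, different from $p$.

If $L_\alg=1-T^2$, then $L(-1)=0$. Choose $b_{10}$ by the Chinese remainder theorem so that $\ell_1$ and $\ell_2$ divide $g(2)$ exactly once, and $\ell_3$ and $\ell_4$ divide $g(-2)$ exactly once.

If $L_\alg=(1-T)^2$, first move $b_{10}$ by $O(\sqrt q)$ so that $g(-2)$ is a square. Then $qL(-1)=4g(-2)$ is a square. Adding $(1,2)$ to $(b_9,b_{10})$ fixes $g(-2)$ and adds $4$ to $g(2)$. After a bounded number of such steps, $\ell_1$ and $\ell_2$ divide $g(2)$ exactly once.

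For large $q$ we stay inside the cube. In both cases Theorem \ref{thm:explicit} gives a K3 surface over $\bF_q$ with $L$-function $L_\alg L_\trc$, and it has $1+t+q^2$ points. \qed

\end{document}
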